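\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newcommand{\one}{\mathbf 1}
\newcommand{\cG}{\mathcal G}
\newcommand{\eps}{\varepsilon}

\title{The Exact-Repair Trade-off for All Parameters}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
An $(n,k,d,\alpha,\beta,M)$-ERRC (exact-repair regenerating code) spreads a file of size $M$ over $n$ nodes of size $\alpha$. Any $k$ nodes determine the file, and a lost node can be rebuilt from $\beta$ symbols sent by each of any $d$ others. We determine the $\alpha/M$-versus-$\beta/M$ trade-off for every $n>d\ge k$, with no linearity assumption. It is the trade-off attained by cascade codes and moulin codes, as Elyasi and Mohajer conjectured. The converse is a weighted sum of entropy inequalities over an infinite family of nested conditional copies.
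\end{abstract}

\maketitle

\section{Introduction}

A storage system pays for reliability twice: in the space its nodes occupy, and in the traffic needed to replace a node that breaks. Regenerating codes were introduced to measure how one cost can be exchanged for the other.

\begin{dfn}\label{dfn:errc}\cite{DGWWR10,RSK11}
An \emph{$(n,k,d,\alpha,\beta,M)$-ERRC} consists of a file $\Phi$, which is a finite random variable of entropy $M$, and functions $W_1,\dots,W_n$ of $\Phi$, such that
(a) $H(W_a)\le\alpha$ for every node $a$;
(b) any $k$ of the $W_a$ determine $\Phi$; and
(c) for every node $b$ and every set of $d$ other nodes, each node $a$ in the set can compute from $W_a$ a message $S_{a\to b}$ with $H(S_{a\to b})\le\beta$, so that the $d$ messages determine $W_b$.
\end{dfn}

All functions here are arbitrary, and the messages may depend on the set of helpers. The \emph{trade-off region} of $(n,k,d)$ is the closure of the set of pairs $(\alpha/M,\beta/M)$ over all such codes. To find this region is the basic problem about exact repair.

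The cut-set bound \cite{DGWWR10} solves the analogous problem for functional repair. Tian \cite{Tian14} showed that it is not tight for exact repair when $(n,k,d)=(4,3,3)$. Stronger outer bounds followed; see \cite{MT15,SPKVSK16,Duursma15}. For $k=d$, the region of linear codes was found in \cite{PK15,EMT15,Duursma15} and is attained by layered codes \cite{TSAVK15} and determinant codes \cite{EM16}. After settling further small cases \cite{Tian15,Tian26a}, Tian \cite{Tian26b} recently proved that the same region is optimal among all codes with $k=d$. For $k<d$, the only complete answers we know of in the literature are for $k\le3$ \cite{SPKVSK16,SSK15}.

The best constructions for general parameters are the cascade codes of Elyasi and Mohajer \cite{EM19} and the moulin codes of Duursma, Li, and Wang \cite{DLW20}. The two families have the same parameters. Put $q:=d-k+1$, and for $0\le p\le k$ put
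\begin{equation}\label{eq:corner}
\begin{gathered}
\alpha_p:=\sum_{j=0}^p(q-1)^{p-j}\binom kj,\qquad
\beta_p:=\sum_{j=1}^p(q-1)^{p-j}\binom{k-1}{j-1},\\
M_p:=k\alpha_p-\binom k{p+1},
\end{gathered}
\end{equation}
where $0^0=1$. For all $n>d\ge k\ge p\ge1$, there is a linear $(n,k,d,\alpha_p,\beta_p,M_p)$-ERRC over every field of size at least $n$. This is the main theorem of \cite{DLW20} with $s=p+1$; see also \cite[Theorem~1]{EM19}. Elyasi and Mohajer conjectured that these codes are optimal. We prove the conjecture.

\begin{thm}[main theorem]\label{thm:main}
For all integers $n>d\ge k\ge1$, the trade-off region of $(n,k,d)$ is
\[
\operatorname{conv}\bigl\{(\alpha_p/M_p,\ \beta_p/M_p):1\le p\le k\bigr\}+\mathbb R_{\ge0}^2 .
\]
\end{thm}

In particular, the region does not depend on $n$. Neither nonlinear maps nor helper-dependent messages enlarge it. The boundary has a short description in suitable coordinates.

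\begin{pro}[closed form]\label{pro:closed}
For an $(n,k,d,\alpha,\beta,M)$-ERRC, put $\Delta:=k\alpha-M$ and $E:=\alpha-q\beta$. Then $\Delta\ge\max(E,0)$, and for $0\le\mu\le k-2$,
\[
\beta\ \ge\ \beta_\mu\,\frac{(\mu+2)\Delta-kE}{\binom k{\mu+1}}
+\beta_{\mu+1}\,\frac{kE-(\mu+1)\Delta}{\binom k{\mu+2}} .
\]
These inequalities cut out the region in Theorem~\ref{thm:main}.
\end{pro}

For instance, the region of $(n,4,6)$ is given by $M\le18\beta$, $6M\le11\alpha+42\beta$, $34M\le89\alpha+142\beta$, $M\le3\alpha+3\beta$, and $M\le4\alpha$.

The proof starts from the conditional copies that Tian used for $k=d$. Give every node some side information and put $k$ of the nodes in order. Each of these $k$ nodes then obtains new side information, namely a copy of all the old side information together with the earlier nodes. The repair property forces the new side information to reveal a certain amount about the messages sent to those earlier nodes.

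When $k<d$, the remaining $q$ nodes need side information as well, and the next round must take it from the $k$ outputs of this one. This leads to a branching family of copies, which we index by words. We choose weights on the words so that everything one round produces is exactly used up by the next. We then stop each branch according to a rule that looks at all suffixes of its word. The sum of the resulting inequalities turns out to be tight at two neighboring corners.

\subsection{Organization}
Section~\ref{sec:back} proves the two entropy inequalities we need. Section~\ref{sec:tailor} defines words, their copies, and their weights. Section~\ref{sec:example} evaluates the weights for $(k,d)=(3,4)$. Section~\ref{sec:general} proves the general bound and shows that it is tight. Appendix~\ref{sec:connection} relates the argument to earlier converses.

\section{Entropy Backbone}\label{sec:back}

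Fix an ERRC and discard all but $d+1$ of its nodes. From now on $n=d+1=k+q$, so each pair $a\ne b$ has a single message $S_{a\to b}$. Let $\bar\alpha$ be the average of $H(W_a)$ over nodes, and let $\bar\beta$ be the average of $H(S_{a\to b})$ over ordered pairs. Put
\[
\delta:=k\bar\alpha-M,\qquad \eps:=\bar\alpha-q\bar\beta .
\]

A \emph{channel at node $a$} is a stochastic map from $W_a$ to a finite set. If $Y$ is jointly distributed with $W_a$, then the conditional law of $Y$ given $W_a$ is such a channel. We call it the \emph{copy of $Y$ at $a$}. Its output has the same joint law with $W_a$ as $Y$ does, and hence the same joint law with every message leaving $a$. This is the device behind the copy lemma \cite{ZY98,DFZ11}.

In the next two lemmas the nodes are numbered $1,\dots,n$ in any way. Each $U_a$ is the output of a channel at node $a$, and these outputs are independent given $\Phi$. Write
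\[
Z:=(U_1,\dots,U_n),\qquad Y_i:=(W_1,\dots,W_{i-1},Z).
\]
The first lemma is a one-receiver form of the ordered repair bound of \cite{Duursma15,Tian26b}.

\begin{lem}[repair]\label{lem:repair}
For every $j\le k$,
\[
I(W_j;Y_j)+\sum_{i=j+1}^kI(S_{i\to j};Y_i)\ \ge\
H(W_j)-\sum_{a=k+1}^nH(S_{a\to j})+\sum_{i=j+1}^nI(S_{i\to j};U_i).
\]
\end{lem}

\begin{proof}
The tuple $Y_j$ and the messages $S_{i\to j}$ with $i>j$ determine $W_j$. So
\[
H(W_j\mid Y_j)=\sum_{i=j+1}^nI(W_j;S_{i\to j}\mid Y_j,S_{j+1\to j},\dots,S_{i-1\to j}).
\]
In the $i$th term, the conditioning variables include $U_i$, while $Y_i$ determines both $W_j$ and the conditioning variables. Hence that term is at most $H(S_{i\to j}\mid U_i)-H(S_{i\to j}\mid Y_i)$. Drop the subtracted entropy when $i>k$, and rearrange.
\end{proof}

\begin{lem}[disclosure]\label{lem:disclose}
Let $U_a^\flat$ be a function of $U_a$ for each $a$. Define $Z^\flat$ and $Y_i^\flat$ from the $U^\flat_a$ as above. Then
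\[
\sum_{i=1}^k\bigl(I(W_i;Y_i)-I(W_i;Y_i^\flat)\bigr)\ \le\
\sum_{a=1}^n\bigl(I(W_a;U_a)-I(W_a;U_a^\flat)\bigr).
\]
\end{lem}

\begin{proof}
By the chain rule the left-hand side is $I(W_1,\dots,W_k;Z\mid Z^\flat)$, which is at most $H(Z\mid Z^\flat)-H(Z\mid\Phi,Z^\flat)$. The first entropy is at most $\sum_aH(U_a\mid U_a^\flat)$. The second equals $\sum_aH(U_a\mid W_a,U_a^\flat)$ by conditional independence.
\end{proof}

\section{A Purpose-Built Family of Copies}\label{sec:tailor}

\subsection{Letters and words}
We call the elements of $[k]:=\{1,\dots,k\}$ \emph{slots}, to keep them apart from nodes. A \emph{letter} is a pair $(i,K)$ with $i\in[k]$ and $K\subseteq[k]\setminus\{i\}$. We call $K$ its \emph{window}. A \emph{word} is a finite sequence of letters
\[
w=(i_1,K_1)\cdots(i_t,K_t),\qquad t\ge0 .
\]
Put $D(w):=K_1\cap\dots\cap K_t$, with $D(\varnothing):=[k]$ for the empty word $\varnothing$. For $w\neq\varnothing$, let $w^\flat$ be $w$ without its first letter.

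Given a linear order $\prec$ on the slots, let $P_j$ be the set of slots before $j$. For $w\ne\varnothing$, let $w[j]$ be $w$ with its last window $K_t$ replaced by $K_t\cap P_j$. If $\prec$ is uniformly random and $(i,K)$ is a letter, then $P_i=K$ with probability
\[
\sigma(K):=\frac1{k\binom{k-1}{|K|}} .
\]

\subsection{The copy attached to a word}
A \emph{placement} of a nonempty word with last window $K$ is a node $a$ together with an injection $\phi$ from $K$ to the other nodes. For each word $w$ and each placement we define a channel $U_w$ at $a$, by induction on the length of $w$. The channel of the empty word is constant.

Suppose the channels are defined for words as long as $w$. Take an injection $\pi$ from slots to nodes and an order $\prec$ on the slots. The \emph{experiment} $(w,\pi,\prec)$ draws the file and then draws the following outputs, independently given the file. Here $K_t$ is the last window of $w$.
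\begin{itemize}
\item At the node $\pi(j)$, use $U_{w[j]}$, placed by restricting $\pi$ to $K_t\cap P_j$.
\item At each of the $q$ nodes outside the image of $\pi$, use $U_w$, placed by restricting $\pi$ to $K_t$.
\end{itemize}
Let $Z$ be the tuple of these $n$ outputs. For $w=\varnothing$, $Z$ is constant.

Now let $(i,K)$ be a letter and let $(a,\phi)$ be a placement of $w(i,K)$. Choose $(\pi,\prec)$ independently of the file, uniformly subject to
\[
\pi(i)=a,\qquad \pi|_K=\phi,\qquad P_i=K,
\]
and run the experiment $(w,\pi,\prec)$. Define $U_{w(i,K)}$ to be the copy at $a$ of
\[
\bigl(\pi,\ \prec,\ (W_{\pi(l)})_{l\in K},\ Z\bigr).
\]

\begin{lem}[nesting]\label{lem:nest}
For every $w\ne\varnothing$ and every placement, $U_{w^\flat}$ can be realized as a function of $U_w$.
\end{lem}

\begin{proof}
This is trivial for one-letter words. For a word $w(i,K)$ with $w\ne\varnothing$, apply the induction hypothesis to each component of $Z$. Doing so turns the experiment $(w,\pi,\prec)$ into the experiment $(w^\flat,\pi,\prec)$. Hence it turns $U_{w(i,K)}$ into $U_{w^\flat(i,K)}$.
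\end{proof}

We attach three numbers to a nonempty word. Averaging over uniform placements, put
\begin{gather*}
R(w):=\mathbb E\,I(W_a;U_w),\qquad
G(w):=\mathbb E\sum_{l\in D(w)}I(S_{a\to\phi(l)};U_w),\\
\rho(w):=R(w)-R(w^\flat),
\end{gather*}
where $R(\varnothing):=0$. Lemma~\ref{lem:nest} gives $\rho\ge0$. Clearly $G(w)\le|D(w)|\,\bar\beta$, and all three functions are bounded.

\subsection{One round}
For a function $F$ on nonempty words, define the total of $F$ over the inputs of an experiment by
\[
\Lambda F(w):=qF(w)+\mathbb E_\prec\sum_{j\in[k]}F(w[j]),\qquad \Lambda F(\varnothing):=0 .
\]

\begin{lem}[one round]\label{lem:round}
For every word $w$,
\begin{align}
\sum_{(i,K)}\sigma(K)\Bigl(G\bigl(w(i,K)\bigr)+\one_{i\in D(w)}R\bigl(w(i,K)\bigr)\Bigr)
&\ \ge\ \Lambda G(w)+|D(w)|\,\eps,\label{eq:G}\\
\sum_{(i,K)}\sigma(K)\,\rho\bigl(w(i,K)\bigr)
&\ \le\ \Lambda\rho(w)+\one_{w=\varnothing}\,\delta.\label{eq:rho}
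\end{align}
\end{lem}

\begin{proof}
Run the experiment $(w,\pi,\prec)$ with $\pi$ and $\prec$ uniform. Number the nodes $\pi(j)$ first, in the order $\prec$, and the other $q$ nodes last. Given $\prec$, each input channel has a uniform placement. Given $P_i=K$, the tuple $(\pi,\prec,Y)$, where $Y$ is the variable that Section~\ref{sec:back} attaches to the node $\pi(i)$, is the one copied in the definition of $U_{w(i,K)}$. Its placement is again uniform.

Sum Lemma~\ref{lem:repair} over the nodes $\pi(j)$ with $j\in D(w)$, and average. The messages from $\pi(i)$ that appear are those to the slots of $D(w)\cap P_i$. This set equals both $D(w(i,P_i))$ and $D(w[i])$. The messages from the last $q$ nodes that appear are those to the slots of $D(w)$. This gives \eqref{eq:G}.

For $w\ne\varnothing$, inequality \eqref{eq:rho} is the average of Lemma~\ref{lem:disclose}, with the functions $U_a^\flat$ supplied by Lemma~\ref{lem:nest}. For $w=\varnothing$, its left-hand side is the average of $\sum_{i\le k}I(W_i;W_1,\dots,W_{i-1})$, which is $k\bar\alpha-M=\delta$.
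\end{proof}

\subsection{Balancing weights}
Define nonnegative numbers $\omega_{k-1},\dots,\omega_0$ by
\[
\Bigl(q-1+\frac{k+1}k\Bigr)\omega_{k-1}=1,\qquad
\Bigl(q-1+\frac{k+1}{c+1}\Bigr)\omega_c=(q-1)\,\omega_{c+1}\quad(c<k-1).
\]
Equivalently,
\begin{equation}\label{eq:omega}
(q-1)\,\omega_c+\sum_{e=c}^{k-1}\frac{k+1}{e+1}\,\omega_e=1\qquad(0\le c\le k-1).
\end{equation}
Give the letter $(i,K)$ the weight $\lambda(K):=\omega_{|K|}\sigma(K)$. Give a word $w$ the product $\lambda(w)$ of the weights of its letters. The letters have total weight $\sum_c\omega_c$, which is at most $k/(k+1)$ by \eqref{eq:omega} with $c=0$. Therefore
\[
\sum_w\lambda(w)\le k+1,
\]
and all the series below converge absolutely.

\begin{lem}[balance]\label{lem:balance}
For every word $v$, slot $i$, and function $F$,
\[
\sum_K\lambda(K)\,\Lambda F\bigl(v(i,K)\bigr)=\sum_K\sigma(K)\,F\bigl(v(i,K)\bigr).
\]
\end{lem}

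\begin{proof}
Let $F_c$ be the average of $F(v(i,K))$ over windows of size $c$. The right-hand side is $\frac1k\sum_cF_c$.

Now take a uniform window $K$ of size $e$ and a uniform order. The slots of $K$ cut the other $k-e$ slots into $e+1$ gaps, each of expected size $\frac{k-e}{e+1}$. So the expected number of slots $j$ with $|K\cap P_j|=c$ is $\frac{k+1}{e+1}$ for $c<e$, and is $\frac{k+1}{e+1}-1$ for $c=e$. By symmetry, $K\cap P_j$ is uniform among the windows of its size. Thus the left-hand side is
\[
\frac1k\sum_e\omega_e\Bigl((q-1)F_e+\frac{k+1}{e+1}\sum_{c\le e}F_c\Bigr).
\]
By \eqref{eq:omega}, each $F_c$ has coefficient $1/k$.
\end{proof}

\subsection{Hits and live words}
The $s$th letter of $w$ is a \emph{hit} if $i_s\in K_1\cap\dots\cap K_{s-1}$. The first letter is always a hit. Let $h(w)$ be the number of hits, and let $\mathcal H(w)$ be the set of their slots. Since $i_s\notin K_s$, the slots of the hits are distinct and lie outside $D(w)$. For any two words $u,v$ we have
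\begin{equation}\label{eq:concat}
h(uv)=h(u)+|\mathcal H(v)\cap D(u)| .
\end{equation}

Fix an integer $\mu$ with $0\le\mu\le k-1$. It selects the segment of the boundary to be proved. A word is \emph{live} if each of its suffixes, itself included, has at most $\mu$ hits. Prefixes and suffixes of live words are live. Neither the number of hits nor liveness depends on the last window.

For $0\le h\le\mu$, choose a set $\mathcal H$ of $h$ slots and a slot $i\notin\mathcal H$. Let $\xi_h$ be the total weight of the words $u$ such that $i\in D(u)$ and
\[
h(u')+|\mathcal H\cap D(u')|\le\mu\quad\text{for every nonempty suffix $u'$ of $u$.}
\]
The weights are invariant under permutations of the slots, so $\xi_h$ does not depend on the choice of $(\mathcal H,i)$. The empty word qualifies, so $\xi_h\ge1$. Put
\[
\theta_h:=\xi_h+\xi_{h+1}+\dots+\xi_\mu,\qquad\theta_{\mu+1}:=0 .
\]

\begin{lem}[prefix mass]\label{lem:prefix}
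If $v$ is live and $i\in D(v)$, then
\[
\sum_{u:\ uv\text{ live},\ i\in D(u)}\lambda(u)=\xi_{h(v)} .
\]
In particular, $\sum_{w\text{ live}}\lambda(w)\,|D(w)|=k\xi_0$.
\end{lem}

\begin{proof}
By \eqref{eq:concat}, the sum is the one defining $\xi_{h(v)}$, with $\mathcal H=\mathcal H(v)$. For the second claim, take $v=\varnothing$ and sum over $i$.
\end{proof}

An \emph{outcome} is a word $x=w(i,K)$ with $w$ live. Its \emph{mass} is $\nu(x):=\lambda(w)\sigma(K)$. Every nonempty live word is an outcome, and we call the other outcomes \emph{spent}. Finally, put
\[
B:=\sum_{x\text{ spent}}\nu(x)\,|D(x)| .
\]
The numbers $\xi_h$, $\theta_h$, and $B$ depend only on $k$, $q$, and $\mu$. Section~\ref{sec:general} proves that every code satisfies
\begin{equation}\label{eq:bound}
B\bar\beta\ \ge\ k\xi_0\,\eps-\theta_0\,\delta .
\end{equation}

\section{The Special Case $(k,d)=(3,4)$}\label{sec:example}

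We first see what \eqref{eq:bound} says in a small case. Nothing later depends on this section.

Let $k=3$, $q=2$, and $\mu=1$. Then $(\omega_2,\omega_1,\omega_0)=(\frac37,\frac17,\frac1{35})$. So a letter with a window of size $2$ has weight $\frac17$, and one with a window of size $1$ has weight $\frac1{42}$. A word is live exactly when the slot of each letter avoids the previous window.

Consider the nonempty live words $w$ with $3\in D(w)$. Let $y_c$ be the total weight of those whose last window has size $c$. To extend such a word within this class, there are two choices of slot after a window of size $1$, and one choice after a window of size $2$. The first letter also has two choices. Hence
\[
y_1=\tfrac1{42}(2+2y_1+y_2),\qquad y_2=\tfrac17(2+2y_1+y_2),
\]
which gives $y_1=\frac1{17}$ and $y_2=\frac6{17}$.

Therefore $\xi_0=1+y_1+y_2=\frac{24}{17}$. For $\xi_1$, the last window must also avoid slot $1$, so $\xi_1=1+y_1+\frac12y_2=\frac{21}{17}$.

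An outcome $w(i,K)$ is spent when $i$ lies in the last window of $w$. It contributes to $B$ only if that window has a second slot, and that slot belongs to $D(w)$ and precedes $i$. Hence $B=3\cdot\frac12y_2=\frac9{17}$.

Now \eqref{eq:bound} reads $9\bar\beta\ge72\eps-45\delta$, that is,
\[
5M\le7\bar\alpha+17\bar\beta .
\]
This holds with equality at $(\alpha_1,\beta_1,M_1)=(4,1,9)$ and at $(\alpha_2,\beta_2,M_2)=(7,3,20)$. In general we will not compute the weights. We will prove directly that equality holds at two corners.

\section{General Bound}\label{sec:general}

Throughout this section, $0\le\mu\le k-1$ is fixed.

\subsection{Summing the rounds}\label{sec:sum}

\begin{pro}[weighted bound]\label{pro:bound}
Every ERRC satisfies \eqref{eq:bound}.
\end{pro}

\begin{proof}
Recall that hit counts and liveness do not depend on the last window. So Lemma~\ref{lem:balance} gives, for any numbers $c_0,\dots,c_\mu$ and any bounded $F$,
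\begin{equation}\label{eq:transfer}
\sum_{w\text{ live}}\lambda(w)\,c_{h(w)}\,\Lambda F(w)
=\sum_{x\text{ live outcome}}\nu(x)\,c_{h(x)}\,F(x).
\end{equation}
Let $\mathcal X$ be the set of outcomes $w(i,K)$ whose last letter is a hit, that is, those with $i\in D(w)$.

First, multiply \eqref{eq:G} by $\lambda(w)$ and sum over live $w$. By \eqref{eq:transfer}, the $G$-terms of the live outcomes cancel. With Lemma~\ref{lem:prefix}, we are left with
\begin{equation}\label{eq:sumG}
\sum_{x\text{ spent}}\nu(x)G(x)+\sum_{x\in\mathcal X}\nu(x)R(x)\ \ge\ k\xi_0\,\eps .
\end{equation}

Next, multiply \eqref{eq:rho} by $\lambda(w)\theta_{h(w)}$ and sum over live $w$. For an outcome $x=w(i,K)$, we have $\theta_{h(w)}=\theta_{h(x)}+\xi_{h(x)-1}$ if $x\in\mathcal X$, and $\theta_{h(w)}=\theta_{h(x)}$ otherwise. By \eqref{eq:transfer}, the terms $\nu(x)\theta_{h(x)}\rho(x)$ of the live outcomes cancel. We are left with
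\begin{equation}\label{eq:sumrho}
\sum_{x\text{ spent}}\nu(x)\,\theta_{h(x)}\,\rho(x)
+\sum_{x\in\mathcal X}\nu(x)\,\xi_{h(x)-1}\,\rho(x)\ \le\ \theta_0\,\delta .
\end{equation}

We claim that the two sums over $\mathcal X$ are equal. Indeed, $R(x)$ is the sum of $\rho$ over the nonempty suffixes of $x$, and every such suffix of a member of $\mathcal X$ lies in $\mathcal X$. Fix $v(i,K)\in\mathcal X$. The word $uv(i,K)$ lies in $\mathcal X$ exactly when $uv$ is live and $i\in D(u)$. Its mass is then $\lambda(u)\,\nu(v(i,K))$. By Lemma~\ref{lem:prefix}, the coefficient of $\rho(v(i,K))$ in $\sum_{\mathcal X}\nu R$ is $\nu(v(i,K))\,\xi_{h(v)}$. This is the claim.

Subtracting \eqref{eq:sumrho} from \eqref{eq:sumG} now yields
\begin{equation}\label{eq:final}
\sum_{x\text{ spent}}\nu(x)\bigl(G(x)-\theta_{h(x)}\,\rho(x)\bigr)\ \ge\ k\xi_0\,\eps-\theta_0\,\delta .
\end{equation}
Since $G(x)\le|D(x)|\bar\beta$ and $\rho(x)\ge0$, the left-hand side is at most $B\bar\beta$.
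\end{proof}

\subsection{Equality at two corners}

\begin{pro}[tightness]\label{pro:tight}
For $p=\mu$ and for $p=\mu+1$,
\[
B\beta_p=k\xi_0\binom{k-1}p-\theta_0\binom k{p+1}.
\]
Moreover, $\alpha_p-q\beta_p=\binom{k-1}p$.
\end{pro}

\begin{proof}
We exhibit bounded functions $R^*$ and $G^*$ on words for which every inequality used in Section~\ref{sec:sum} is an equality. They are plain counts. We do not need them to be the entropies of any code.

\emph{The counts.} For $I\subseteq[k]$, put $m_I:=(q-1)^{p-|I|}$ if $|I|\le p$, and $m_I:=0$ otherwise. Then $\sum_Im_I=\alpha_p$, and $\sum_{I\ni j}m_I=\beta_p$ for each slot $j$. Put
\[
\hat m_J:=q\,m_J+\one_{|J|=p+1}.
\]
For every $i\in J$ we have $\hat m_J=m_J+m_{J\setminus\{i\}}$. Consequently, if $f(I)$ does not depend on whether $i\in I$, then
\begin{equation}\label{eq:pair}
\sum_Im_I\,f(I)=\sum_{J\ni i}\hat m_J\,f(J).
\end{equation}
Taking $f=1$ gives $\alpha_p=q\beta_p+\binom{k-1}p$, which is the last claim.

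For a word $w$, define the upward-closed family
\[
\cG_w:=\bigl\{J\subseteq[k]:\ h(v)+|J\cap D(v)|\ge p+1\text{ for some suffix $v$ of $w$}\bigr\}.
\]
The empty suffix is allowed, so $\cG_w$ contains every set of size $p+1$. Put
\[
R^*(w):=\sum_{I\in\cG_w}m_I,\qquad
G^*(w):=\sum_{l\in D(w)}\ \sum_{I\in\cG_w,\ I\ni l}m_I ,
\]
and $\rho^*(w):=R^*(w)-R^*(w^\flat)\ge0$. Note that $R^*(\varnothing)=G^*(\varnothing)=0$.

\emph{One round.} Let $w$ be live and fix an order $\prec$. If $w=\varnothing$, read $w[i]$ as $\varnothing$. For $|I|\le p$, the definition of $\cG$ gives
\[
I\in\cG_{w[i]}\iff I\cap P_i\in\cG_w,\qquad
I\in\cG_{w(i,P_i)}\iff (I\cap P_i)\cup\{i\}\in\cG_w .
\]
Since $w$ is live and $\mu\le p$, the empty set is not in $\cG_w$. So every $J\in\cG_w$ has an \emph{entry slot} $e(J)$, namely the first $i\in J$ for which $(J\cap P_i)\cup\{i\}\in\cG_w$. By \eqref{eq:pair},
\[
R^*(w[i])=\sum_{\substack{J\in\cG_w,\ J\ni i\\ e(J)\prec i}}\hat m_J,\qquad
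R^*\bigl(w(i,P_i)\bigr)=\sum_{\substack{J\in\cG_w,\ J\ni i\\ e(J)\preceq i}}\hat m_J .
\]
For $j\prec i$, the same two formulas hold when the sums are restricted to sets that contain $j$.

Subtract the two formulas and sum over $i$. Each $J\in\cG_w$ is counted once, at its entry slot, so
\[
\sum_i\Bigl(R^*\bigl(w(i,P_i)\bigr)-R^*(w[i])\Bigr)
=\sum_{J\in\cG_w}\hat m_J=qR^*(w)+\binom k{p+1}.
\]
If $w\ne\varnothing$, subtract the same identity for the live word $w^\flat$. Averaging over $\prec$, we obtain \eqref{eq:rho} with equality, with $\rho^*$ in place of $\rho$ and $\binom k{p+1}$ in place of $\delta$.

Next fix $j\in D(w)$, and consider the sets $J\in\cG_w$ that contain $j$. Those with $e(J)\preceq j$ make up $R^*(w(j,P_j))$. Those with $e(J)=i\succ j$ make up the $l=j$ term of $G^*(w(i,P_i))-G^*(w[i])$. Together they give
\[
\sum_{J\in\cG_w,\ J\ni j}\hat m_J=q\sum_{I\in\cG_w,\ I\ni j}m_I+\binom{k-1}p .
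\]
Summing over $j\in D(w)$ and averaging over $\prec$, we obtain \eqref{eq:G} with equality, with $G^*$ and $R^*$ in place of $G$ and $R$, and $\binom{k-1}p$ in place of $\eps$.

Thus the computation of Section~\ref{sec:sum} gives \eqref{eq:final} with equality for the starred functions.

\emph{Spent outcomes.} Let $x$ be spent. Then some suffix $v$ of $x$ has $h(v)=\mu+1\ge p$. So every set that meets $D(v)$ lies in $\cG_v\subseteq\cG_x$. Since $D(x)\subseteq D(v)$, we get
\[
G^*(x)=|D(x)|\,\beta_p .
\]
It remains to show that $\theta_{h(x)}\rho^*(x)=0$. If $h(x)=\mu+1$, then $\theta_{h(x)}=0$. Otherwise $h(x)\le\mu\le p$, and $v$ is a suffix of $x^\flat$. A set $I\in\cG_x\setminus\cG_{x^\flat}$ would satisfy $h(x)+|I\cap D(x)|\ge p+1$. It would then meet $D(x)\subseteq D(v)$, and so lie in $\cG_v\subseteq\cG_{x^\flat}$, a contradiction. Hence $\rho^*(x)=0$.

The left-hand side of the starred version of \eqref{eq:final} is therefore $B\beta_p$.
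\end{proof}

\subsection{The region}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The codes with parameters \eqref{eq:corner}, together with space sharing, show that the stated set is contained in the trade-off region.

For the converse, substitute the definitions of $\eps$ and $\delta$ into \eqref{eq:bound}. The result is
\[
\theta_0M\le k\theta_1\,\bar\alpha+(B+qk\xi_0)\,\bar\beta .
\]
All coefficients are nonnegative and $\theta_0>0$. Since $\bar\alpha\le\alpha$ and $\bar\beta\le\beta$, every ERRC satisfies
\begin{equation}\label{eq:facet}
\theta_0M\le k\theta_1\,\alpha+(B+qk\xi_0)\,\beta
\end{equation}
for each $0\le\mu\le k-1$. By Proposition~\ref{pro:tight}, this is an equality at $(\alpha_p,\beta_p,M_p)$ for $p=\mu$ and for $p=\mu+1$.

It suffices to find $z_1,\dots,z_k\ge0$ with
\[
\sum_pz_p\alpha_p\le\alpha,\qquad\sum_pz_p\beta_p\le\beta,\qquad M\le\sum_pz_pM_p .
\]
Note that $(\alpha_1,\beta_1)=(d,1)$ and $\alpha_k=q\beta_k$. There are three cases; the unmentioned $z_p$ are zero.
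\begin{itemize}
\item If $\alpha\ge d\beta$, take $z_1=\beta$. For $\mu=0$ we have $\theta_1=0$, so \eqref{eq:facet} says $M\le M_1\beta$.
\item If $\alpha\le q\beta$, take $z_k=\alpha/\alpha_k$, and use $M\le k\alpha=z_kM_k$.
\item Otherwise there is $1\le\mu\le k-1$ with $\alpha_\mu/\beta_\mu\ge\alpha/\beta>\alpha_{\mu+1}/\beta_{\mu+1}$. Write $(\alpha,\beta)=z_\mu(\alpha_\mu,\beta_\mu)+z_{\mu+1}(\alpha_{\mu+1},\beta_{\mu+1})$ with nonnegative coefficients. Then \eqref{eq:facet} says $M\le z_\mu M_\mu+z_{\mu+1}M_{\mu+1}$.\qedhere
\end{itemize}
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pro:closed}]
Inequality \eqref{eq:facet} is the same as $B\beta\ge k\xi_0E-\theta_0\Delta$.

Let $\mu\le k-2$. For $p=\mu$ and $p=\mu+1$, the vectors $\bigl(\binom{k-1}p,\binom k{p+1}\bigr)$ have slopes $k/(p+1)$, so they are linearly independent. As $\theta_0>0$, Proposition~\ref{pro:tight} forces $B>0$. It also shows that $(k\xi_0E-\theta_0\Delta)/B$ is the unique linear form in $(E,\Delta)$ that takes the values $\beta_\mu$ and $\beta_{\mu+1}$ at these two vectors. The right-hand side in Proposition~\ref{pro:closed} takes the same values.

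For $\mu=k-1$, Proposition~\ref{pro:tight} gives $B=0$ from $p=k$, and then $k\xi_0=\theta_0$ from $p=k-1$. So \eqref{eq:facet} says $\Delta\ge E$. Finally, $\Delta\ge0$ is $M\le k\alpha$. These are all the inequalities used in the proof of Theorem~\ref{thm:main}.
\end{proof}

\section{Discussion}

The converse uses only the averages $\bar\alpha$ and $\bar\beta$ over one set of $d+1$ nodes. So it also applies to systems with unequal nodes and links, in terms of these averages.

It tolerates errors as well. Suppose that conditions (b) and (c) of Definition~\ref{dfn:errc} hold only up to a conditional entropy of $\eta$. Then Lemma~\ref{lem:round} holds with $\eps-\eta$ and $\delta+\eta$ in place of $\eps$ and $\delta$. Hence \eqref{eq:facet} changes by at most $(k\xi_0+\theta_0)\eta$. By Fano's inequality, allowing a vanishing error probability does not enlarge the region.

Two questions remain. Our sum runs over infinitely many words, and we do not know how few conditional copies suffice for a given $(k,d)$. Also, \cite{DLW20} bounds the traffic that moulin codes need to repair several nodes at once. It is natural to ask whether the present method gives tight converses for that problem too.

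\appendix
\section{Connection to Other Bounds}\label{sec:connection}

Duursma \cite{Duursma15} introduced the ordered repair bound. He iterated it for linear codes by conditioning on intersections of subspaces. Tian \cite{Tian26b} replaced the intersections by conditional copies and thereby settled $k=d$ for all codes. Lemma~\ref{lem:repair} is a form of their ordered bound. Lemma~\ref{lem:disclose} is a conditional form of Tian's estimate of what independent copies reveal about the file. The channel of a one-letter word is essentially Tian's copy. The counts $m_I$ in Proposition~\ref{pro:tight} come from the tensor and wedge factors of a moulin node \cite{DLW20}.

The new ingredients are the following three.
\begin{itemize}
\item A copy made at one node is reused at all $n$ nodes of a new experiment, in a fresh random order. Lemma~\ref{lem:balance} makes this reuse exact for every $q$.
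\item Every suffix of a word is tracked along with the word. The stopping rule refers to all suffixes, and it is what keeps each round tight at two corners.
\item The disclosure inequality is applied to the increment from $w^\flat$ to $w$. By Lemma~\ref{lem:prefix}, the weight that this increment needs depends only on the number of hits and is nonnegative.
\end{itemize}

\end{document}
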